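\documentclass[10pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\Sy}{\mathbb{S}^d}
\newcommand{\ep}{\varepsilon}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Pu}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\bar}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\fl}{fl}

\begin{document}

\title[The sharp rate in stochastic homogenization]{The sharp rate of stochastic homogenization for convex fully nonlinear elliptic equations}
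\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study uniformly elliptic equations in nondivergence form which are convex in the Hessian, may depend on the gradient, and have a finite range of dependence. We prove that the homogenization error for the Dirichlet problem is at most $\ep^{1/2-o(1)}$, in every dimension $d\geq2$ and for every ellipticity ratio, and we show by example that no larger exponent is valid for this class. The proof rests on a nearly uniform gradient bound for the approximate correctors. This comes from the ABP inequality and a convex concentration inequality which requires no product structure.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to find the speed at which the solutions of
\begin{equation}\label{e.pde}
F\!\left(D^2u^\ep,Du^\ep,\frac x\ep,\omega\right)=f \quad\mbox{in}\ U,\qquad u^\ep=g\quad\mbox{on}\ \partial U,
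\end{equation}
converge, as $\ep\to0$, to the solution of the effective problem
\begin{equation}\label{e.hom}
\bar F(D^2u,Du)=f\quad\mbox{in}\ U,\qquad u=g\quad\mbox{on}\ \partial U.
\end{equation}

For stationary-ergodic, uniformly elliptic $F$, almost sure convergence was proved by Caffarelli, Souganidis and Wang~\cite{CSW} when $F$ does not depend on the gradient, and by Armstrong and Smart~\cite{AS1} in general. The obstacle in the second case is the lack of a gradient bound for the approximate correctors, which~\cite{AS1} circumvents by infimal convolution. Under a finite range of dependence, Armstrong and Smart~\cite{AS2} later obtained an error of order $\ep^\alpha$, for a small and unspecified exponent $\alpha$ depending on the dimension and the ellipticity. To our knowledge this has remained the best estimate for nonlinear equations, including convex ones. Sharp exponents have been available only for linear equations in media built from independent random variables~\cite{AL,GT}.

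Here we treat all equations which are convex in the Hessian, and in particular the Bellman equations of stochastic control, under a finite range of dependence. We prove the missing gradient bound for the correctors, up to a factor $\ep^{-o(1)}$, and deduce that the error is at most $\ep^{1/2-o(1)}$. The exponent depends on neither the dimension nor the ellipticity, and it is optimal for this class. It differs from the exponent $1$ of the linear theory.

\subsection*{The assumptions}

Let $d\geq2$, and let $(\Omega,\F,\P)$ be a probability space with a measure-preserving action $(\tau_z)_{z\in\Z^d}$. The operator $F:\Sy\times\Rd\times\Rd\times\Omega\to\R$ is measurable in $\omega$, and we usually omit this variable. For a Borel set $V\subseteq\Rd$, let $\F(V)$ be the $\sigma$-algebra generated by the random variables $F(M,p,y)$ with $y\in V$. Given $0<\lambda\leq\Lambda$, we write $\Pu^+(M)$ and $\Pu^-(M)$ for the maximum and minimum of $-\tr(aM)$ over $\lambda I\leq a\leq\Lambda I$. We assume the following, for constants $\gamma,K_0>0$ and $\sigma\in(\frac12,1]$ and all values of the arguments.

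\begin{enumerate}
\item[(F1)] {\it Stationarity and finite range of dependence}: we have $F(M,p,y,\tau_z\omega)=F(M,p,y+z,\omega)$ for $z\in\Z^d$, and $\F(V)$ and $\F(W)$ are independent whenever $\dist(V,W)\geq1$.
\smallskip
\item[(F2)] {\it Uniform ellipticity and Lipschitz continuity}:
\[
\Pu^-(M-N)-\gamma|p-q|\leq F(M,p,y)-F(N,q,y)\leq\Pu^+(M-N)+\gamma|p-q|.
\]
\item[(F3)] {\it Boundedness and continuity in space}: $|F(0,0,y)|\leq K_0$ and
\[
|F(M,p,y)-F(M,p,z)|\leq K_0(1+|M|+|p|)|y-z|^\sigma.
\]
\item[(F4)] {\it Convexity}: the map $M\mapsto F(M,p,y)$ is convex.
\end{enumerate}

We call $(d,\lambda,\Lambda,\gamma,K_0,\sigma)$ the \emph{data}. No convexity in $p$ and no differentiability is required. Concave operators are covered as well, by passing to $-F(-M,-p,y)$.

\subsection*{The main results}

The operator $\bar F$ is the usual effective operator of~\cite{CSW,AS1}. It is recalled in Section~\ref{s.corr}.

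\begin{thm}\label{t.main}
Assume (F1)--(F4) and fix $\kappa>0$. There is a random variable $\X\geq1$, each of whose moments is bounded in terms of $\kappa$ and the data, with the following property. Let $U$ be a bounded domain satisfying a uniform exterior ball condition, $f\in C^{0,1}(\bar U)$ and $g\in C^{0,1}(\partial U)$. Then the solutions of~\eqref{e.pde} and~\eqref{e.hom} satisfy
\begin{equation}\label{e.main}
\sup_U|u^\ep-u|\leq C\ep^{\frac12-\kappa}\qquad\mbox{for every}\ 0<\ep\leq\X^{-1},
\end{equation}
where $C$ depends only on $\kappa$, the data, $U$ and the norms of $f$ and $g$.

If moreover $F$ does not depend on $p$, $f=0$ and $D^2u$ is bounded in $U$, then~\eqref{e.main} holds with $\frac23$ in place of $\frac12$, and with $C$ depending also on $\sup_U|D^2u|$.
\end{thm}

The exponent $\frac12$ cannot be improved, even when the limit is a quadratic polynomial.

\begin{thm}\label{t.sharp}
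For every $d\geq2$ and $\kappa>0$ there is an operator satisfying (F1)--(F4) such that, for $U=B_1$, $f=0$ and $g=\frac12$, we have $u(x)=\frac12|x|^2$ and, almost surely,
\[
\sup_U|u^\ep-u|\geq\ep^{\frac12+\kappa}\qquad\mbox{for all sufficiently small}\ \ep.
\]
\end{thm}

The last result concerns the approximate corrector $\phi_R$, the unique bounded solution of
\begin{equation}\label{e.cell}
R^{-2}\phi_R+F(M+D^2\phi_R,p,y)=0\quad\mbox{in}\ \Rd.
\end{equation}
We say that a family of events indexed by $R\geq2$ has \emph{overwhelming probability} if, for every $q$, the complements have probability at most $CR^{-q}$. Here $C$ may depend only on $q$, the data and the exponents fixed in the statement.

\begin{thm}\label{t.corr}
Assume (F1)--(F4) and fix $\kappa>0$ and $n\geq1$. For each $(M,p)\in\Sy\times\Rd$, with overwhelming probability,
\[
R\left|R^{-2}\phi_R+\bar F(M,p)\right|+|D\phi_R|+|D^2\phi_R|\leq R^\kappa(1+|M|+|p|)\quad\mbox{in}\ B_{R^n}.
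\]
\end{thm}

The rate $R^{-1}$ for the cell problem is also optimal for the class: see Remark~\ref{r.cell}.

Let us say what is not proved. Our arguments use (F4) in an essential way, and we do not know whether an exponent independent of the ellipticity exists for nonconvex equations. The ellipticity ratio in Theorem~\ref{t.sharp} grows as $\kappa\to0$. For a fixed large ratio, our results place the best exponent between $\frac12$ and $\frac12+13(d-1)\lambda/\Lambda$. We do not know whether $\frac23$ is optimal in the second part of Theorem~\ref{t.main}. Finally, our tail bounds are weaker than the exponential ones which~\cite{AS2} obtains for its smaller exponent.

\subsection*{Literature review}

The qualitative theory for linear equations goes back to Papanicolaou and Varadhan~\cite{PV} and Yurinskii~\cite{Y}. The first rate for nonlinear equations in random media, a subalgebraic one, is due to Caffarelli and Souganidis~\cite{CS}. The algebraic rate of~\cite{AS2} is an ingredient of our proof. For linear equations with a product structure, Armstrong and Lin~\cite{AL} found the optimal size of the approximate correctors. Guo and Tran~\cite{GT} obtained the rate $\ep$ for the Dirichlet problem on the lattice with i.i.d.\ coefficients, up to a logarithm if $d=2$, and emphasized that this rate is governed by the gradient of the corrector. Further algebraic estimates for linear equations under a finite range of dependence are in~\cite{AFL,HM}. Under that hypothesis alone, the exponents above appear to be new even for linear equations. For rates in periodic media, see~\cite{CM,KL,ST}.

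Several of our tools are borrowed. The combination of large-scale regularity, Green's function bounds and concentration follows~\cite{AL}, which builds on Avellaneda and Lin~\cite{AvL} and Gloria and Otto~\cite{GO}. Proposition~\ref{p.conc} is modeled on the inequalities of Talagrand~\cite{T} and of Boucheron, Bousquet, Lugosi and Massart~\cite{BBLM} for independent variables. Multiscale decompositions of the domain are familiar for sums of dependent variables; see~\cite{BCZ}. Perturbed test functions are due to Evans~\cite{E}. The mollification of subsolutions of convex equations is Krylov's method~\cite{K} for finite difference schemes, where the opposite bound is known to be the harder one~\cite{BJ}. Random traps exploited by a controller appear in a counterexample of~\cite{AS3}.

\subsection*{Outline of the paper}

Section~\ref{s.ideas} is an informal account of the argument. We prove the concentration inequality in Section~\ref{s.conc}, Theorem~\ref{t.corr} in Section~\ref{s.corr}, Theorem~\ref{t.main} in Section~\ref{s.main} and Theorem~\ref{t.sharp} in Section~\ref{s.sharp}.

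\section{An overview of the argument}\label{s.ideas}

Suppose that $D^2\phi_R$ is bounded and that we alter the medium in a collection of unit cubes. By convexity, $\phi_R(0)$ increases by at most the integral over these cubes of the Green's function of the linearized equation. We know little about this function, since the linearized coefficients may have long-range correlations. However, the ABP inequality bounds its $L^{d/(d-1)}$ norm by $CR$, and $d/(d-1)\leq2$. So the influences of the cubes have $\ell^2$ norm $O(R)$, and for independent cubes Talagrand's inequality would show that $\phi_R(0)$ fluctuates by $O(R)$.

To deal with a finite range of dependence, we cut a large cube into independent blocks separated by thin corridors, and repeat this inside each block a bounded number of times. The corridors may depend on the blocks in any way. They are harmless because a martingale spends little time in a thin slab. Once $\phi_R$ is known to be flat to order $R$, an iteration over scales bounds its gradient.

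For the Dirichlet problem, we mollify $u$ at a scale $h$ and add the corresponding average of correctors. Convexity makes the result a subsolution of~\eqref{e.pde} up to an error $h+\ep/h$. The first term comes from freezing $Du$, and the second from the gradient of the correctors. The choice $h=\ep^{1/2}$ gives one half of~\eqref{e.main}.

Supersolutions cannot be averaged. For the other half, we show that a mollification of $u^\ep$ is a subsolution of~\eqref{e.hom}, with the same error. The test functions are built by extrapolation: if $v_0$ is a supersolution and $v_1$ is a subsolution of a convex equation, then $(1+\vartheta)v_0-\vartheta v_1$ is a supersolution for $\vartheta>0$. We take $v_0$ to be a corrected paraboloid and $v_1$ an average of corrected paraboloids. The resulting error is $\vartheta$ times the quantity being estimated, and can be absorbed.

In the example, rewards are scattered at mutual distance $L$. A controller who can steer toward them gains nearly $L^{-1}$ per unit time, if the ellipticity ratio is large. We make steering free only when $Du^\ep$ lies in certain thin slabs. The effective equation collects the full gain in these slabs. If $L$ is slightly larger than $\ep^{-1/2}$, then the slabs can be made so narrow that the heterogeneous equation does not.

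\section{A concentration inequality}\label{s.conc}

Let $\T$ be a finite rooted tree, and let $\xi=(\xi_Q)_{Q\in\T}$ be random variables, with $\xi_Q$ taking values in a finite set $E_Q$. We denote by $\xi^Q$ the family consisting of $\xi_Q$ and the variables attached to all descendants of $Q$. We assume that
\begin{equation}\label{e.tree}
\mbox{for every}\ Q,\ \mbox{the families}\ \xi^{Q'},\ \mbox{with}\ Q'\ \mbox{a child of}\ Q,\ \mbox{are independent.}
\end{equation}
Nothing is assumed about the dependence between $\xi_Q$ and its descendants. Given a function $Y$ on $E:=\prod_QE_Q$ and $x\in E$, let $|\nabla Y|(x)$ be the least Euclidean norm of a vector $g\in[0,\infty)^\T$ such that
\begin{equation}\label{e.slope}
Y(x')\leq Y(x)+\sum_Qg_Q\one_{\{x_Q\neq x'_Q\}}\quad\mbox{for every}\ x'\in E.
\end{equation}

\begin{prop}\label{p.conc}
Suppose that $\T$ has at most $k$ generations and~\eqref{e.tree} holds. Then, for every $q\geq2$,
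\[
\big\|Y(\xi)-\E[Y(\xi)]\big\|_{L^q}\leq C(k,q)\big\||\nabla Y|(\xi)\big\|_{L^q}.
\]
\end{prop}

\begin{proof}
We argue by induction on $k$, and first remove the dependence on the root $o$. Define
\[
Z(x):=\min_{h}\bigg\{|h|+\max_{x'\in E}\Big(Y(x')-\sum_{Q\neq o}h_Q\one_{\{x_Q\neq x'_Q\}}\Big)\bigg\},
\]
where $h$ ranges over $[0,\infty)^{\T\setminus\{o\}}$. The function $Z$ does not depend on $x_o$, and we choose a minimizer $h(x)$ which does not either. Taking $x'=x$ in the maximum, and then testing the minimum with the optimal vector in~\eqref{e.slope}, we find that
\begin{equation}\label{e.YZ}
Y(x)+|h(x)|\leq Z(x)\leq Y(x)+2|\nabla Y|(x).
\end{equation}
Testing the minimum for $Z(x')$ with $h(x)$ and using the triangle inequality for the discrete metric, we also get
\begin{equation}\label{e.Zslope}
Z(x')\leq Z(x)+\sum_{Q\neq o}h_Q(x)\one_{\{x_Q\neq x'_Q\}}.
\end{equation}
By~\eqref{e.YZ}, it suffices to show that $\|Z-\E Z\|_{L^q}\leq C\||h|\|_{L^q}$. If $k=1$, then $Z$ is constant.

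Otherwise $Z$ is a function of the independent families $\xi^{Q_1},\xi^{Q_2},\ldots$ attached to the children of $o$. Let $\F_i$ be generated by the first $i$ of them, let $\E_i$ denote integration over the $i$th, and let $\Gamma_i$ be the norm of the restriction of $h$ to the $i$th subtree. By~\eqref{e.Zslope} and the induction hypothesis,
\[
\E_i|Z-\E_iZ|^r\leq C\,\E_i[\Gamma_i^r]\quad\mbox{for}\ r\in\{2,q\}.
\]
The martingale differences $\Delta_i:=\E[Z-\E_iZ\,|\,\F_i]$ of $Z$ therefore satisfy $\E[\Delta_i^2\,|\,\F_{i-1}]\leq C\E[\Gamma_i^2\,|\,\F_{i-1}]$ and $\E|\Delta_i|^q\leq C\E[\Gamma_i^q]$. The Burkholder--Rosenthal inequality gives
\[
\E|Z-\E Z|^q\leq C\,\E\Big[\Big(\sum_i\E[\Gamma_i^2\,|\,\F_{i-1}]\Big)^{q/2}\Big]+C\sum_i\E[\Gamma_i^q].
\]
The dual form of Doob's inequality allows us to drop the conditional expectations in the first term, at the cost of a constant depending on $q$ (see~\cite{B} for both inequalities). Since $\sum_i\Gamma_i^2=|h|^2$ and $q\geq2$, both terms are at most $C\E[|h|^q]$.
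\end{proof}

\section{The approximate correctors}\label{s.corr}

In this section $C$ and $c$ denote positive constants depending only on the data and on the exponents fixed in each statement. We may always assume that $\kappa$ is small and $R$ is large. Since $\kappa$ is arbitrary, it is enough to prove each estimate with a fixed multiple of $\kappa$ in place of $\kappa$.

\subsection*{Preliminaries}

We measure the flatness of a function in a ball $B$ by
\[
\fl(w,B):=\min_{l\ \mathrm{affine}}\ \sup_B|w-l|.
\]
We use the Evans--Krylov theorem in the form due to Safonov~\cite{S}; see also~\cite[Chapters 6 and 8]{CC}. If $\mu,\ep\in[0,1]$ and $f$ is Lipschitz, then the Dirichlet problem for $\mu w+F(D^2w,\ep Dw,y)=f$, with continuous boundary values on a bounded domain with exterior balls, has a unique solution. This solution is locally $C^{2,\beta}$ for some $\beta>0$, and solutions in $B_1$ satisfy
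\begin{equation}\label{e.EK}
\|w\|_{C^{2,\beta}(B_{1/2})}\leq C\big(1+\|w\|_{L^\infty(B_1)}+\|f\|_{C^{0,1}(B_1)}\big).
\end{equation}
Thus all our solutions are classical. Subtracting an affine function and rescaling gives
\begin{equation}\label{e.EK2}
|D^2w(0)|\leq C\Big(1+\fl(w,B_1)+\|f\|_{C^{0,1}(B_1)}+\sup_{B_1}\big(\mu|w|+\ep|Dw|\big)\Big).
\end{equation}

Given $(M,p)$, set $m:=1+|M|+|p|$ and
\begin{equation}\label{e.G}
G(N,y):=m^{-1}F(M+mN,p,y).
\end{equation}
This operator satisfies (F1)--(F4) with constants independent of $(M,p)$, and has no gradient dependence. By~\cite[Theorems 1.1 and 1.2]{AS2} it has an effective operator, namely $\bar G(N)=m^{-1}\bar F(M+mN,p)$, where $\bar F(\cdot,p)$ is the effective operator of $F(\cdot,p,\cdot)$. The only consequence of those theorems we need is the following.

\begin{prop}[\cite{AS2}]\label{p.AS}
There is $\alpha_0(d,\lambda,\Lambda)\in(0,1]$ such that, for $r\geq1$, the solution of $G(D^2w,y)=\bar G(0)$ in $B_r$ with $w=0$ on $\partial B_r$ satisfies
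\[
\P\Big[\sup_{B_r}|w|\geq Cr^{2-\alpha_0}\Big]\leq Ce^{-r}.
\]
\end{prop}

Suppose that $\chi,\chi'\in C^2(B_r)$ are bounded by $\eta r^2$. Then $\chi-\chi'-C\eta|y|^2$ has an interior maximum, and so
\begin{equation}\label{e.comp}
\inf_{B_r}G(D^2\chi',y)\leq\sup_{B_r}G(D^2\chi,y)+C\eta.
\end{equation}
Applying this to the functions in Proposition~\ref{p.AS} and to their averages, and sending $r\to\infty$, we recover the standard facts that $\bar F$ inherits (F2), (F4) and the bound $|\bar F(0,0)|\leq K_0$, and that $F\mapsto\bar F$ preserves order.

Let $B$ be a ball of radius $r$. We call $\chi\in C^2(B)$ a \emph{corrector for $N$ of accuracy $\eta$ in $B$} if
\[
|\chi|\leq\eta r^2\quad\mbox{and}\quad|G(N+D^2\chi,y)-\bar G(N)|\leq\eta\quad\mbox{in}\ B.
\]
It is then a corrector for any other $N'$, of accuracy $\eta+C|N-N'|$. Hence, to obtain correctors for all matrices and balls in a polynomial range, we need only take a union bound over polynomially many events.

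\subsection*{Regularity on large scales}

The next lemma is deterministic. We use it for large $t$ to bound Hessians and for small $t$ to bound gradients.

\begin{lem}\label{l.flat}
For each $\kappa\in(0,1]$ there are $\theta,\delta\in(0,\frac12)$ with the following property. Let $B=B_r(y_0)$ and $t>0$, and suppose that every $N$ with $|N|\leq t/\delta$ has a corrector of accuracy $\delta t$ in $B$. If $w\in C^2(B)$ satisfies $\fl(w,B)\leq tr^2$ and $|G(D^2w,y)-\bar G(0)|\leq\delta t$, then
\[
\fl(w,B_{\theta r}(y_0))\leq\theta^{-\kappa}t(\theta r)^2.
\]
\end{lem}

\begin{proof}
We use only the ellipticity of $G$ and the ellipticity and convexity of $\bar G$. So we may normalize to $B=B_1$, $t=1$, $\bar G(0)=0$ and $|w|\leq1$. By the Evans--Krylov theorem, solutions of $\bar G(D^2w)=0$ with $|w|\leq1$ satisfy $\fl(w,B_\theta)\leq C_0\theta^2$ for $\theta\leq\frac12$. Fix $\theta$ so that $C_0<\theta^{-\kappa}$.

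Suppose the claim fails for $G_j,\bar G_j,w_j$ with $\delta_j\to0$, and let $\chi_{j,N}$ be the correctors. The function $w_j-\chi_{j,0}$ is bounded and satisfies $\Pu^-\leq2\delta_j$ and $\Pu^+\geq-2\delta_j$. By the Krylov--Safonov estimate, along a subsequence, $w_j\to w$ and $\bar G_j\to\bar G$ locally uniformly. If $P$ is a quadratic polynomial with Hessian $N$ and $w-P$ has a strict local maximum, then $w_j-P-\chi_{j,N}$ has a local maximum nearby. At that point
\[
\delta_j\geq G_j(D^2w_j,y)\geq G_j(N+D^2\chi_{j,N},y)\geq\bar G_j(N)-\delta_j.
\]
Thus $w$ is a viscosity subsolution of $\bar G=0$, and likewise a supersolution. Then $\fl(w_j,B_\theta)<\theta^{2-\kappa}$ for large $j$, a contradiction.
\end{proof}

\begin{prop}\label{p.reg}
Fix $\kappa>0$ and $n\geq1$. With overwhelming probability, the following holds for all $y_0\in B_{R^n}$, $r,t\in[1,R^n]$ and $w\in C^2(B_r(y_0))$. If $|G(D^2w,y)|\leq t$ and $\fl(w,B_r(y_0))\leq tr^2$, then $\fl(w,B_1(y_0))\leq R^\kappa t$.
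\end{prop}

\begin{proof}
By Proposition~\ref{p.AS} and stationarity, with overwhelming probability every $|N|\leq R^{3n}$ has a corrector of accuracy $C(1+|N|)s^{-\alpha_0}$ in every ball of radius $s\in[R^\kappa,R^n]$ centered in $B_{R^n}$. Set $r_j:=\theta^jr$ and $t_j:=C\delta^{-1}\theta^{-j\kappa}t$. As long as $r_j\geq R^\kappa$, we have $C(1+t_j/\delta)r_j^{-\alpha_0}\leq\delta t_j$, and Lemma~\ref{l.flat} carries the bound $\fl(w,B_{r_j}(y_0))\leq t_jr_j^2$ from $j$ to $j+1$. At the first $j$ with $r_j<R^\kappa$ we obtain $\fl(w,B_1(y_0))\leq CR^{(n+2)\kappa}t$.
\end{proof}

\subsection*{The proof of Theorem~\ref{t.corr}}

In view of~\eqref{e.G}, it suffices to consider the bounded solution $\phi$ of $R^{-2}\phi+G(D^2\phi,y)=0$. By comparison $|\phi|\leq CR^2$, and by uniqueness $\phi(y+z,\omega)=\phi(y,\tau_z\omega)$ for $z\in\Z^d$.

\smallskip
\emph{Step 1: the Hessian.} Proposition~\ref{p.reg}, with $r=R$ and $t=C$, and~\eqref{e.EK2} show that, for every $\kappa$ and $n$, with overwhelming probability,
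\begin{equation}\label{e.hess}
|D^2\phi|\leq R^\kappa\quad\mbox{in}\ B_{R^n}.
\end{equation}

\emph{Step 2: the tree.} Let $k:=\lceil1+1/\kappa\rceil$, $b:=\lceil R^{(1+\kappa)/k}\rceil$ and $S:=b^k$. Then $b\leq2R^\kappa$ and $R^{1+\kappa}\leq S\leq CR^{1+\kappa}$. The root of $\T$ is the cube $Q_*$ of side $S$ centered at the origin. The children of a cube are its $b^d$ congruent subcubes, and we stop at cubes of side $b$. Let $Q^\circ$ be the cube concentric with $Q$ whose side is shorter by one, and define the corridor
\[
C_Q:=Q^\circ\setminus\bigcup\{(Q')^\circ:Q'\ \mbox{is a child of}\ Q\}.
\]
The corridors partition $Q_*^\circ$. Each is covered by at most $d(b+1)$ slabs of the form $\{|y_i-a|\leq\frac12\}$.

Let $\xi_Q$ list the values of $G$, rounded to multiples of $R^{-2}$, on a fine finite net of $\{|N|\leq R^\kappa\}\times C_Q$. If the net is fine enough, $\xi_Q(\omega)=\xi_Q(\omega')$ implies that $|G(\cdot,\cdot,\omega)-G(\cdot,\cdot,\omega')|\leq CR^{-2}$ on this set. The family $\xi^Q$ is $\F(Q^\circ)$-measurable, and the sets $Q^\circ$ of one generation are at distance at least one from each other. So~\eqref{e.tree} follows from (F1).

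\smallskip
\emph{Step 3: the influence of the corridors.} Let $\Omega'$ be the event that $|D^2\phi|\leq R^\kappa$ in $Q_*$, and fix $\omega\in\Omega'$. Let $G_*$ be the mollification of $G$ in $N$ at scale $R^{-2}$, and put $a(y):=-D_NG_*(D^2\phi(y),y)$. This field is H\"older continuous, and $\lambda I\leq a\leq\Lambda I$. Write $\mathcal Lw:=R^{-2}w-\tr(aD^2w)$. If $\phi'$ is the solution in another environment $\omega'\in\Omega'$, then convexity gives, in $Q_*^\circ$,
\begin{align*}
\mathcal L(\phi'-\phi)&\leq G(D^2\phi',y,\omega)-G(D^2\phi',y,\omega')+CR^{-2}\\
&\leq CR^{-2}+CR^\kappa\sum_Q\one_{\{\xi_Q(\omega)\neq\xi_Q(\omega')\}}\one_{C_Q}.
\end{align*}
Let $\mathsf g\geq0$ be the Green's function of $\mathcal L$ in $B:=B_{S/4}$ with pole at the origin, extended by zero, and let $\pi\geq0$ be the corresponding boundary measure. Thus
\begin{equation}\label{e.rep}
w(0)=\int_B\mathsf g\,\mathcal Lw+\int_{\partial B}w\,d\pi\quad\mbox{for}\ w\in C^2(\bar B).
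\end{equation}
Testing with $1$ and with $\sum_i\cosh(cy_i/R)$ gives $\int\mathsf g\leq R^2$ and $\pi(\partial B)\leq Ce^{-cS/R}$. Hence, writing $\mathsf g(V):=\int_V\mathsf g$,
\begin{equation}\label{e.cert}
\phi(0,\omega')\leq\phi(0,\omega)+C+\sum_Qg_Q(\omega)\one_{\{\xi_Q(\omega)\neq\xi_Q(\omega')\}},\qquad g_Q(\omega):=CR^\kappa\mathsf g(C_Q).
\end{equation}

We claim that $|g(\omega)|\leq CR^{1+3\kappa}$. Let $Q$ have side $s$, and let $\Sigma=\{|y_i-a_0|\leq\frac12\}$ be a slab meeting it. Take a standard cutoff $\psi$ equal to one on $Q$ and supported in the concentric double $2Q$, and set
\[
\zeta(y):=\psi(y)\Big(3s-\sqrt{1+(y_i-a_0)^2}\Big).
\]
Then $0\leq\zeta\leq3s\one_{2Q}$ and $\mathcal L\zeta\geq c\one_{\Sigma\cap Q}-Cs^{-1}\one_{2Q}$. By~\eqref{e.rep} and H\"older's inequality, with $d':=d/(d-1)$,
\[
\mathsf g(\Sigma\cap Q)\leq Cs^{-1}\mathsf g(2Q)+Cs\one_{2Q}(0)\leq C\|\mathsf g\|_{L^{d'}(2Q)}+CS\one_{2Q}(0).
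\]
The ABP inequality says that $\|\mathsf g\|_{L^{d'}(B)}\leq CS$. The cubes $2Q$ of one generation have bounded overlap and $d'\leq2$, so the right side has $\ell^2$ norm at most $CS$ over each generation. Summing over the slabs and the $k$ generations gives $|g(\omega)|\leq CR^\kappa bS$, as claimed.

\smallskip
\emph{Step 4: fluctuations and bias.} Define
\[
Y(x):=\inf_{\omega\in\Omega'}\Big(\phi(0,\omega)+\sum_Qg_Q(\omega)\one_{\{\xi_Q(\omega)\neq x_Q\}}\Big).
\]
A limit point of $g(\omega)$ along a minimizing sequence satisfies~\eqref{e.slope}, so $|\nabla Y|\leq CR^{1+3\kappa}$. By~\eqref{e.cert}, $|Y(\xi)-\phi(0)|\leq C$ on $\Omega'$. Proposition~\ref{p.conc} and Chebyshev's inequality now show that $|\phi(0)-c_R|\leq R^{1+4\kappa}$ with overwhelming probability, where $c_R:=\E[Y(\xi)]$. By stationarity, the same holds at all lattice points of $B_{2R^n}$. Interpolating with~\eqref{e.hess}, we obtain, with overwhelming probability,
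\[
|\phi-c_R|\leq CR^{1+4\kappa}\quad\mbox{and}\quad|G(D^2\phi,y)+R^{-2}c_R|\leq CR^{-1+4\kappa}\quad\mbox{in}\ B_{R^n}.
\]
We may assume that $n\geq2/\alpha_0$. Apply~\eqref{e.comp} in both directions, with $r=R^n$, to $\phi-c_R$ and the function in Proposition~\ref{p.AS}. This yields the deterministic bound $|R^{-2}c_R+\bar G(0)|\leq CR^{-1+4\kappa}$. We have thus proved that, for every $\kappa$ and $n$, with overwhelming probability,
\begin{equation}\label{e.size}
|\phi+R^2\bar G(0)|\leq R^{1+\kappa}\quad\mbox{in}\ B_{R^n}.
\end{equation}

\emph{Step 5: the gradient.} Take $\theta$ and $\delta$ from Lemma~\ref{l.flat} with exponent $1$, and set $r_j:=\theta^jR$. Apply~\eqref{e.size} to the operators $G(N+\cdot,\cdot)$ at the scales $r_j\geq R^\kappa$. With overwhelming probability, every $|N|\leq1$ then has a corrector of accuracy $CR^\kappa/r_j$ in $B_{r_j}(y_0)$, for all such $j$ and all $y_0\in B_{R^n}$. Let $t_j:=CR^\kappa/(\delta r_j)$. By~\eqref{e.size}, we may assume that $|G(D^2\phi,y)-\bar G(0)|\leq\delta t_j$ in these balls, and that $\phi$ is within $t_0r_0^2$ of a constant $l_0$ in the largest one.

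As long as $r_j\geq R^{2\kappa}$ we have $t_j/\delta\leq1$, so Lemma~\ref{l.flat} applies. It produces affine functions $l_j$ with
\[
|\phi-l_j|\leq t_jr_j^2=CR^\kappa r_j\quad\mbox{in}\ B_{r_j}(y_0),
\]
up to the first index $J$ with $r_J<R^{2\kappa}$. Consequently $|Dl_{j+1}-Dl_j|\leq CR^\kappa$, and $|Dl_J|\leq CR^\kappa\log R$. Interpolation with~\eqref{e.hess} in $B_{r_J}(y_0)$ gives $|D\phi(y_0)-Dl_J|\leq CR^{3\kappa}$. This completes the proof. \qed

\section{The proof of the error estimate}\label{s.main}

\subsection*{Mollifying a subsolution}

The following deterministic lemma contains the harder half of Theorem~\ref{t.main}. Let $P_\Sigma$ denote convolution with the centered Gaussian density of covariance $\Sigma$. Let $\rho_\eta$ be the Gaussian density of covariance $|\log\eta|^{-2}I$, restricted to $B_1$ and normalized to have mass one.

\begin{lem}\label{l.dual}
Given $K\geq1$, there are $C_1,C,\eta_0>0$, depending only on $d,\lambda,\Lambda$ and $K$, such that the following holds for $0<\eta\leq\eta_0$. Let $H(N,x)$, for $x\in B_4$, and $\bar H(N)$ be convex and uniformly elliptic in $N$, with $|H(0,x)|,|\bar H(0)|\leq K$. Suppose there is a Borel map $N\mapsto\chi_N\in C^2(B_4)$ with finite range such that, for $|N|\leq C_1$,
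\[
|D\chi_N|\leq\eta,\quad|D^2\chi_N|\leq\eta^{-1}\quad\mbox{and}\quad|H(N+D^2\chi_N,x)-\bar H(N)|\leq\eta\quad\mbox{in}\ B_4.
\]
If $w\in C^2(B_4)$ satisfies $|D^2w|\leq1$ and $H(D^2w,x)\leq0$, then
\[
\bar H\Big(\int\rho_\eta\,D^2w\Big)\leq C\eta|\log\eta|^2.
\]
\end{lem}

\begin{proof}
\emph{Step 1: extension.} We may assume that $w(0)=0$ and $Dw(0)=0$. Let $\zeta$ be a cutoff equal to one on $B_2$ and supported in $B_3$. Let $q$ be a smooth convex function with bounded Hessian which vanishes in $B_1$ and has $D^2q\geq I$ outside $B_2$. For large $C$, the function $W:=\zeta w+Cq$ satisfies
\[
W=w\ \mbox{in}\ B_1,\qquad H(D^2W,x)\leq0\ \mbox{in}\ B_4,\qquad\bar H(D^2W)\leq-1\ \mbox{in}\ \Rd\setminus B_2.
\]
We take $C_1$ to be a bound for $|D^2W|$. By convexity, there is $T\in(0,1]$, depending only on $d,\lambda,\Lambda$ and $K$, such that
\begin{equation}\label{e.far}
\bar H(D^2P_\Sigma W)\leq0\quad\mbox{in}\ \Rd\setminus B_3\quad\mbox{whenever}\ \Sigma\leq2\Lambda TI.
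\end{equation}
Define the finite, nonnegative number
\[
A:=\sup\big\{s\,\bar H(D^2P_{s^2I}W(x)):x\in\Rd,\ 0<s\leq\sqrt{\lambda T}\big\}.
\]
It suffices to prove that $A\leq C\eta|\log\eta|$. Indeed, for $s=|\log\eta|^{-1}$, the matrices $D^2P_{s^2I}W(0)$ and $\int\rho_\eta D^2w$ differ by at most $C\eta$.

\smallskip
\emph{Step 2: a mean value inequality.} Let $\bar L(N)=c_0-\tr(aN)$ be a supporting affine function of $\bar H$. Then $\bar L\leq\bar H$ and $\lambda I\leq a\leq\Lambda I$. The function $\psi(\cdot,t):=P_{2ta}W-c_0t$ solves $\partial_t\psi+\bar L(D^2\psi)=0$. Fix $\vartheta\in(0,\frac12]$. We claim that
\begin{equation}\label{e.mv}
W\leq\psi(\cdot,t)+A'\sqrt t\quad\mbox{for}\ t\leq T,\qquad A':=C_2\big(\vartheta A+\vartheta^{-1}\eta|\log\eta|\big),
\end{equation}
provided that $C_2$ is large. All constants in this step are independent of $\vartheta$.

Suppose not. By~\eqref{e.far}, $W\leq\psi$ outside $B_3$. So $W-\psi-A'\sqrt t$ attains a positive maximum over $\Rd\times[0,T]$ at a point $(x_0,s^2)$ with $x_0\in\bar B_3$ and $s>0$. Write $\psi$ for $\psi(\cdot,s^2)$ and set $M_0:=D^2\psi(x_0)$. Differentiating in time gives
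\begin{equation}\label{e.M0}
\bar H(M_0)\geq\bar L(M_0)\geq A'/(2s).
\end{equation}
Let $N(z):=D^2P_{\lambda s^2I}W(z)$, and let $\Gamma$ be the Gaussian density of covariance $s^2(2a-\lambda I)$. Then $D^2\psi=\Gamma*N$ and $\bar H(N(z))\leq CA/s$. Introduce the kernel
\[
k(x,z):=\vartheta^{-1}\big((1+\vartheta)\Gamma(x_0-z)-\Gamma(x-z)\big),
\]
which satisfies
\begin{equation}\label{e.k}
\int k(x,z)\,dz=1,\qquad\vartheta\int k(x,z)N(z)\,dz=(1+\vartheta)M_0-D^2\psi(x).
\end{equation}
We work in $B_r(x_0)$ with $r:=\vartheta s/|\log\eta|$. There
\[
\Gamma(x-z)\leq\Gamma(x_0-z)\exp\big(r|z-x_0|/(\lambda s^2)\big),
\]
so that $k(x,z)\geq0$ if $|z-x_0|\leq\frac12\lambda s|\log\eta|$. The Gaussian tail bound then gives
\begin{equation}\label{e.kneg}
\vartheta\int k_-(x,z)\,dz\leq Ce^{-c|\log\eta|^2}\leq C\eta^2.
\end{equation}

Normalize the functions $\chi_N$ to vanish at $x_0$, and define
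\[
\Phi(x):=\int k(x,z)\chi_{N(z)}(x)\,dz,\qquad\Psi:=\psi+(1+\vartheta)\chi_{M_0}-\vartheta\Phi.
\]
Let $X(x):=\int k(x,z)N(z)\,dz+D^2\Phi(x)$. The terms of $\vartheta D^2\Phi$ in which a derivative falls on $k$ are bounded by $C\eta/s+C\eta r/s^2$. Hence
\[
\Big|\vartheta X(x)-\vartheta\int k(x,z)\big(N(z)+D^2\chi_{N(z)}(x)\big)\,dz\Big|\leq C\eta/s.
\]
By~\eqref{e.kneg} and the bound on $D^2\chi_N$, replacing $k$ by the probability density $k_+/\int k_+$ costs a further $C\eta$. Jensen's inequality therefore gives
\begin{equation}\label{e.Xsub}
\vartheta H(X,x)\leq C(\vartheta A+\eta)/s\quad\mbox{in}\ B_r(x_0).
\end{equation}
By~\eqref{e.k}, $(1+\vartheta)(M_0+D^2\chi_{M_0})=D^2\Psi+\vartheta X$. Using convexity once more,
\begin{equation}\label{e.extra}
(1+\vartheta)\big(\bar H(M_0)-\eta\big)\leq H(D^2\Psi,x)+\vartheta H(X,x)\quad\mbox{in}\ B_r(x_0).
\end{equation}

Now $W-\psi$ has a maximum at $x_0$, and $|\Psi-\psi|\leq C\eta|x-x_0|$. So, for a larger $C$, the function $W-\Psi-C\eta r^{-1}|x-x_0|^2$ has a local maximum in $B_r(x_0)$. Since $W$ is a subsolution, $H(D^2\Psi,x)\leq C\eta/r$ at that point. Together with~\eqref{e.Xsub} and~\eqref{e.extra}, this yields
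\[
s\bar H(M_0)\leq C\big(\vartheta A+\vartheta^{-1}\eta|\log\eta|\big).
\]
For large $C_2$ this contradicts~\eqref{e.M0}, and~\eqref{e.mv} is proved.

\smallskip
\emph{Step 3: absorption.} Fix $x\in\Rd$ and $0<s\leq\sqrt{\lambda T}$, and let $\bar L$ support $\bar H$ at $D^2P_{s^2I}W(x)$. By the definition of $A$, the function
\[
J:=2A/s-\bar L(D^2P_{s^2I/4}W)
\]
is nonnegative. Put $\Sigma:=\frac34s^2I$ and $t_1:=cs^2/\Lambda$, with $c=c(d)$ small. For $0\leq t\leq t_1$, the Gaussian density of covariance $\Sigma$ is at least $\frac78$ times that of covariance $\Sigma-2ta$. Thus $P_\Sigma J\geq\frac78P_{\Sigma-2ta}J$, which implies
\[
\bar H(D^2P_{s^2I}W(x))\leq\frac A{4s}+\frac78\bar L(D^2P_{s^2I-2ta}W(x)).
\]
On the other hand, by~\eqref{e.mv},
\[
\int_0^{t_1}\bar L(D^2P_{s^2I-2ta}W)\,dt=P_{s^2I-2t_1a}\big(W-\psi(\cdot,t_1)\big)\leq A'\sqrt{t_1}.
\]
Averaging in $t$ and taking the supremum over $x$ and $s$, we get $A\leq\frac14A+CA'$. Choosing $\vartheta$ to be a small constant gives $A\leq C\eta|\log\eta|$.
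\end{proof}

\subsection*{A barrier}

Let $U$ be as in Theorem~\ref{t.main}, with exterior balls of radius $r_0$, and write $r_U(x):=\dist(x,\partial U)$. From now on, constants may also depend on $U$ and on the norms of $f$ and $g$.

\begin{lem}\label{l.barrier}
Fix $\alpha\in(0,1)$ and $K>0$. If $V\subseteq U$ is open and $w\in C^2(V)\cap C(\bar V)$ satisfies $\Pu^-(D^2w)-\gamma|Dw|\leq Kr_U^{\alpha-2}$ in $V$, then
\[
w\leq\sup_{\partial V}w+CKr_U^\alpha\quad\mbox{in}\ V.
\]
\end{lem}

\begin{proof}
Let $\Theta(s):=\int_0^se^{-At}t^{\alpha-1}\,dt$, with $\lambda A=(d-1)\Lambda/r_0+\gamma$. Suppose that $w-CK\Theta(r_U)$ attains its maximum at some $x\in V$. Let $B_{r_0}(z)$ be an exterior ball at a boundary point nearest to $x$. The function $\beta:=\Theta(|\cdot-z|-r_0)$ touches $\Theta(r_U)$ from above at $x$, so $w-CK\beta$ has a maximum there too. But at $x$,
\[
\Pu^-(D^2\beta)-\gamma|D\beta|\geq-\lambda\Theta''(r_U)-\lambda A\Theta'(r_U)=\lambda(1-\alpha)e^{-Ar_U}r_U^{\alpha-2},
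\]
which contradicts the hypothesis if $C$ is large.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{t.main}}]
We may assume that $\kappa$ is small, and it suffices to prove the estimates with $4\kappa$ in place of $\kappa$. Set $\alpha:=1-\kappa$ and $v:=u^\ep$. Since $u$ and $v$ are bounded by $C$, we may assume that $\ep$ is smaller than any given constant.

\smallskip
\emph{Step 1: the good event.} For dyadic $R\geq2$, consider the event on which the following both hold:
\begin{itemize}
\item the conclusion of Proposition~\ref{p.reg} for $G=F(\cdot,0,\cdot)$ and $n=4$;
\item the conclusion of Theorem~\ref{t.corr}, with $n=2$, for every $(M,p)$ in an $R^{-1}$-net of $\{|M|+|p|\leq R^4\}$.
\end{itemize}
This event has overwhelming probability. Let $\X$ be twice the largest $R$ for which it fails, and $\X:=2$ if it never does. Then $\X$ has all moments. Given $\ep\leq\X^{-1}$, choose the dyadic $R$ with $\frac12<\ep R\leq1$, for which the event holds.

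For $|M|+|p|\leq\ep^{-3}$, let $\chi_{M,p}(x):=\ep^2\phi_R(x/\ep)$, where $\phi_R$ corresponds to the nearest point of the net. With $m=1+|M|+|p|$, we have in $U$
\begin{equation}\label{e.chi}
|D\chi_{M,p}|+\ep|D^2\chi_{M,p}|+\left|F\!\left(M+D^2\chi_{M,p},p,\tfrac x\ep\right)-\bar F(M,p)\right|\leq C\ep^{1-\kappa}m.
\end{equation}

\emph{Step 2: interior estimates.} For $x_0\in\partial U$, apply Lemma~\ref{l.barrier} to the functions $\pm(v-g(x_0))-C|x-x_0|^\alpha$, and do the same with $u$. We get
\begin{equation}\label{e.bdry}
|u(x)-g(x_0)|+|v(x)-g(x_0)|\leq C|x-x_0|^\alpha.
\end{equation}
In particular both functions oscillate by at most $Cr_U(x)^\alpha$ in $B_{r_U(x)}(x)$. Rescaling~\eqref{e.EK} gives
\begin{equation}\label{e.uint}
|Du|+|D^2u|\leq Cr_U^{\alpha-2}
\end{equation}
and $|D^iv|\leq C\min\{\ep,r_U\}^{-i}r_U^\alpha$ for $i=1,2$. Hence $A:=\sup_Ur_U^{1-\alpha}|Dv|$ is at most $C/\ep$.

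If $r_U(x)\geq2\ep$, apply Proposition~\ref{p.reg} to $\ep^{-2}v(\ep\,\cdot)$ in the ball of radius $r_U(x)/(2\ep)$ about $x/\ep$, with $t=C(r_U^{\alpha-2}+Ar_U^{\alpha-1})(x)$. With~\eqref{e.EK2}, this gives
\[
|D^2v|\leq C\ep^{-\kappa}\big(r_U^{\alpha-2}+Ar_U^{\alpha-1}\big).
\]
We already know this bound where $r_U<2\ep$. Interpolating between it and the oscillation bound, in balls of radius $c\ep^\kappa r_U$ with $c$ small, yields $A\leq C\ep^{-\kappa}+\frac12A$. Therefore
\begin{equation}\label{e.vint}
|Dv|+|D^2v|\leq C\ep^{-2\kappa}r_U^{\alpha-2}.
\end{equation}

\emph{Step 3: a subsolution near $u$.} Fix $h\in[\ep^{1/2},\ep^{1/3}]$, and set
\[
V:=\{r_U>8h\},\qquad\mathcal E:=\ep^{-4\kappa}(h+\ep/h).
\]
Let $\varphi_h$ be a standard even mollifier supported in $B_h$, and let $\chi^z:=\chi_{D^2u(z),Du(z)}$. For $x\in\bar V$ define
\[
w(x):=\int\varphi_h(x-z)\big(u(z)+\chi^z(x)-\chi^z(z)\big)\,dz.
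\]
Put $m:=r_U(x)^{\alpha-2}$. By~\eqref{e.chi} and~\eqref{e.uint},
\[
\Big|D^2w(x)-\int\varphi_h(x-z)\big(D^2u(z)+D^2\chi^z(x)\big)\,dz\Big|\leq C\ep^{1-\kappa}m/h.
\]
Also $|w(x)-u(x)|\leq Ch^2m$, and $|Dw(x)-Du(z)|+|f(x)-f(z)|\leq Chm$ for $z\in B_h(x)$. Jensen's inequality, \eqref{e.chi} and the equation for $u$ now give
\begin{equation}\label{e.sub1}
F\!\left(D^2w,Dw,\tfrac x\ep\right)\leq f+C\mathcal Er_U^{\alpha-2}\quad\mbox{in}\ V.
\end{equation}

\emph{Step 4: a subsolution near $v$.} Let $\eta:=C\ep^{1-\kappa}/h$ and $v_h(x):=\int\rho_\eta(z)v(x+hz)\,dz$. Fix $x_1\in V$, and put $p:=Dv(x_1)$ and $m:=C\ep^{-2\kappa}r_U(x_1)^{\alpha-2}$. By~\eqref{e.vint}, in $B_{4h}(x_1)$ we have $|Dv|+|D^2v|\leq m$ and
\[
F\!\left(D^2v,p,\tfrac x\ep\right)\leq f(x_1)+C_0hm.
\]
We apply Lemma~\ref{l.dual} to the function $(mh^2)^{-1}v(x_1+hx)$ and the operators
\begin{align*}
H(N,x)&:=m^{-1}\big(F(mN,p,(x_1+hx)/\ep)-f(x_1)\big)-C_0h,\\
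\bar H(N)&:=m^{-1}\big(\bar F(mN,p)-f(x_1)\big)-C_0h.
\end{align*}
By~\eqref{e.chi}, its hypotheses hold with $\chi_N(x):=(mh^2)^{-1}\chi_{mN,p}(x_1+hx)$. Since $|Dv_h(x_1)-p|\leq hm$, we conclude that
\begin{equation}\label{e.sub2}
\bar F(D^2v_h,Dv_h)\leq f+C\mathcal Er_U^{\alpha-2}\quad\mbox{in}\ V.
\end{equation}

\emph{Step 5: comparison.} By (F2), \eqref{e.sub1} and~\eqref{e.sub2}, Lemma~\ref{l.barrier} applies to $w-v$ and to $v_h-u$, with $K=C\mathcal E$. For every open $V'\subseteq V$, we deduce that
\begin{equation}\label{e.final}
\sup_U|u-v|\leq\sup_{U\setminus V'}|u-v|+2\sup_{V'}\big(|w-u|+|v_h-v|\big)+C\mathcal E.
\end{equation}
Take $h=\ep^{1/2}$ and $V'=V$. The first term on the right is at most $Ch^\alpha$ by~\eqref{e.bdry}. Since the kernels are even, the second is at most $C\ep^{-2\kappa}h^\alpha$ by~\eqref{e.uint} and~\eqref{e.vint}. Hence $\sup_U|u-v|\leq C\ep^{1/2-4\kappa}$.

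\smallskip
\emph{Step 6: the second statement.} The term $h$ in $\mathcal E$ came only from freezing $f$ and the gradient. So under the additional hypotheses,~\eqref{e.final} holds with $\mathcal E=\ep^{1-4\kappa}/h$. Take $h=\ep^{1/3}$, $h':=\ep^{-\kappa}h$ and $V':=\{r_U>h'\}$, and write $\Delta:=\sup_U|u-v|$.

Since $D^2u$ is bounded, $\Pu^-(\pm D^2(u-v))\leq C$. For $r\leq r_0$ and an exterior ball $B_r(z)$, we compare $\pm(u-v)$ in $U\cap B_{2r}(z)$ with $C(\Delta+r^2)(1-(r/|x-z|)^q)$, where $q$ is a large constant. This gives $|u-v|\leq C(\Delta+r^2)r_U/r$ wherever $r_U\leq r$. Choosing $r$ to be a large multiple of $h'$, we find that
\[
\sup_{U\setminus V'}|u-v|\leq\tfrac14\Delta+C(h')^2.
\]
Next, Proposition~\ref{p.reg} and~\eqref{e.EK2}, in which the gradient term is now absent, give $|D^2v|\leq C\ep^{-\kappa}(1+\Delta r_U^{-2})$ where $r_U\geq2\ep$. Thus $|v_h-v|\leq C\ep^{-\kappa}h^2+C\ep^\kappa\Delta$ in $V'$, while $|w-u|\leq Ch^2$. Inserting these bounds into~\eqref{e.final}, we get $\Delta\leq\frac12\Delta+C\ep^{2/3-4\kappa}$.
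\end{proof}

\section{The optimality of the exponent}\label{s.sharp}

We fix $0<\kappa\leq\frac1{30}$ and take $\lambda=1$ and $\Lambda=(d-1)/\kappa$. We construct an operator for which the error is at least $\ep^{1/2+13\kappa}$. Constants in this section depend only on $d$ and $\kappa$.

\subsection*{The operator}

Let $\nu\in(0,\frac1{100})$ be a constant, to be chosen below. For $j\geq1$ set
\[
t_j:=\frac1{100j^2},\qquad\eta_j:=2^{-j(\frac12-\kappa)},\qquad L_j:=2^{j(\frac12+9\kappa)}.
\]
Choose points $a_j$ so that the balls $B_{2t_j}(a_j)$ are disjoint subsets of $B_1$. Define
\begin{gather*}
b_j(p):=\min\{t_j,(2t_j-|p-a_j|)_+\},\qquad Z_j^k:=\{x\in\Rd:\dist(x_1,\eta_j\Z)\leq k\nu\eta_j\},\\
\mathsf c(p):=\sum_j\min\{b_j(p),\dist(p,Z_j^2)\}.
\end{gather*}
Let $\Pi_j$ be independent random subsets of $\Z^d$, where $\Pi_j$ contains each site independently with probability $L_j^{-d}$. Fix a smooth function $\beta$ with $\one_{B_{1/8}}\leq\beta\leq\one_{B_{1/4}}$, and put $\beta_j(y):=\sum_{z\in\Pi_j}\beta(y-z)$. Finally, let
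\begin{align*}
F_0(M,p,y)&:=\max\big\{-\tr(M-I),\ \Pu^+(M-I)-\mathsf c(p)\big\}+\sum_jb_j(p)\beta_j(y),\\
F(M,p,y)&:=F_0(M,p,y)-\bar F_0(I,p).
\end{align*}
Both operators satisfy (F1)--(F4). Since $\bar F(I,\cdot)=0$, the function $u=\frac12|x|^2$ solves~\eqref{e.hom} in $B_1$ with $f=0$ and $g=\frac12$. Since $F_0(I+N,p,y)\geq-\tr N$, we have $\bar F_0(I,\cdot)\geq0$. The first lemma shows that the effective operator profits from the sets $\Pi_j$.

\begin{lem}\label{l.gain}
If $j$ is large and $p\in B_{t_j}(a_j)\cap Z_j^2$, then $\bar F_0(I,p)\geq L_j^{-1-2\kappa}$.
\end{lem}

\begin{proof}
For such $p$ we have $F_0(I+N,p,y)=\Pu^+(N)+t_j\beta_j(y)$. Write $L=L_j$, $R:=L^3$ and $S:=L\log L$. With probability tending to one, every point of $B_R$ is within distance $S$ of $\Pi_j$, and the conclusion of Theorem~\ref{t.corr} holds with exponent $\frac13$. Fix such an environment. Then $w:=\phi_R-CL^{-2}|y|^2$ attains its maximum over $\bar B_R$ at some $y_0\in B_{R/2}$, and
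\[
\Pu^+(D^2w)+t_j\beta_j\leq\bar F_0(I,p)+CL^{-2}\quad\mbox{in}\ B_R.
\]
By the choice of $\Lambda$, the function $|y|^{1-\kappa}$ solves $\Pu^+=0$ away from the origin. Let $\Theta_0$ be a smooth function which equals it outside $B_{1/8}$ and is at most one in $B_1$. Then $\Theta:=\Theta_0-\frac1{10}S^{-1-\kappa}|y|^2$ satisfies
\[
\Pu^+(D^2\Theta)\geq cS^{-1-\kappa}-C\beta\qquad\mbox{and}\qquad\min_{\partial B_{2S}}\Theta>\max_{\bar B_S}\Theta.
\]
Pick $z\in\Pi_j$ with $|z-y_0|\leq S$, and a small $c_1>0$. The function $w-c_1t_j\Theta(\cdot-z)$ has an interior maximum in $B_{2S}(z)$. At that point $\Pu^+(D^2w)+t_j\beta_j\geq ct_jS^{-1-\kappa}$. Thus $\bar F_0(I,p)\geq ct_jS^{-1-\kappa}-CL^{-2}$, which gives the claim.
\end{proof}

\subsection*{A barrier around each reward}

From now on $2^{-j-1}<\ep\leq2^{-j}$ with $j$ large. We write $L=L_j$, $Z^k=Z^k_j$ and $\ell:=\eta_j/\ep$. Then $\ell$ is comparable to $\ep^{-1/2-\kappa}$, and
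\[
e:=L^{-1}(\ell/L)^{1/2}\leq C\ep^{\frac12+13\kappa}.
\]
For $0<\mu\leq\frac18$, let $\Xi_\mu$ be a smooth $1$-periodic function such that
\begin{gather*}
\Xi_\mu''=-1\ \mbox{on}\ [-\mu,\mu],\qquad\Xi_\mu''\geq\mu\ \mbox{on}\ [2\mu,1-2\mu],\\
-1\leq\Xi_\mu''\leq8\mu,\qquad|\Xi_\mu|+|\Xi_\mu'|\leq16\mu.
\end{gather*}
The next lemma shows that the heterogeneous equation profits much less.

\begin{lem}\label{l.zeta}
If $\nu$ is small enough, then for each $z\in\Rd$ there is a smooth function $\zeta_z$, supported in $B_L(z)$, such that $|\zeta_z|\leq CL$, $|D\zeta_z|\leq C$ and
\[
-\Delta\zeta_z\geq\beta(\cdot-z)-Ce,\qquad\Pu^-(D^2\zeta_z)\geq\beta(\cdot-z)-Ce-C\ell^{-1}\one_{\{\ep y\notin Z^4\}}.
\]
\end{lem}

\begin{proof}
Let $\psi$ be a cutoff equal to one on $B_{1/2}$ and supported in $B_1$. Set $\varrho:=(1+|y-z|^2/\ell^2)^{1/2}$ and $\mathfrak m:=\ell^{-1}\varrho^{1/2-d}$, and define
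\begin{gather*}
\zeta^1:=C\psi\Big(\frac{y-z}\ell\Big)\Big(\ell-\sqrt{1+|y-z|^2}\Big),\\
\zeta^2:=\frac{\ell\,\varrho^{5/2-d}}{d-5/2},\qquad\zeta^3:=K\ell^2\,\Xi_{4\nu}(y_1/\ell)\,\mathfrak m.
\end{gather*}
The function $\zeta^1$ is concave in $B_{\ell/2}(z)$ and uniformly so in $B_1(z)$, while $|D^2\zeta^1|\leq C\mathfrak m$ outside $B_{\ell/2}(z)$. Hence
\[
-\Delta\zeta^1\geq\Pu^-(D^2\zeta^1)\geq\beta(\cdot-z)-C\mathfrak m.
\]
Direct computation gives $-\Delta\zeta^2\geq\frac12\mathfrak m$, $|D^2\zeta^2|\leq C\mathfrak m$ and
\[
\big|D^2\zeta^3-K\mathfrak m\,\Xi_{4\nu}''(y_1/\ell)\,e_1\otimes e_1\big|\leq CK\nu\mathfrak m,
\]
with $C$ independent of $K$ and $\nu$. Note that $\Xi_{4\nu}''(y_1/\ell)=-1$ if $\ep y\in Z^4$. Choosing first $K$ large and then $\nu$ small, we obtain
\[
-\Delta(\zeta^2+\zeta^3)\geq\tfrac14\mathfrak m\ \ \mbox{in}\ \Rd,\qquad\Pu^-(D^2(\zeta^2+\zeta^3))\geq\tfrac14\mathfrak m\ \ \mbox{if}\ \ep y\in Z^4,
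\]
and $|D^2(\zeta^2+\zeta^3)|\leq C\mathfrak m\leq C/\ell$ everywhere. For large $C'$, the function
\[
\zeta_z:=\psi((y-z)/L)\big(\zeta^1+C'(\zeta^2+\zeta^3)\big)
\]
thus satisfies the two inequalities in $B_{L/2}(z)$. Outside this ball, $|D^2\zeta_z|\leq C\mathfrak m\leq Ce$, because $d\geq2$. The bounds on $\zeta_z$ and $D\zeta_z$ follow from the formulas.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{t.sharp}}]
The probability that some ball of radius $L_j$ centered in $B_{2^{j+1}}$ contains more than $j$ points of $\Pi_j$ is at most $C^j/j!$. By the Borel--Cantelli lemma, we may assume that this does not happen for large $j$. Let $s:=\ep^{1/2+12\kappa}$, and define
\[
\zeta(x):=s\Big(-\tfrac12|x-a_j|^2+K'\eta_j^2\,\Xi_{\nu/2}(x_1/\eta_j)\Big).
\]
Since $\Xi_{\nu/2}''(x_1/\eta_j)\geq\nu/2$ outside $Z^1$, we can choose the constant $K'$ so that
\begin{equation}\label{e.macro}
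\Pu^+(D^2\zeta)\leq-s\ \ \mbox{outside}\ Z^1,\qquad\Pu^+(D^2\zeta)\leq Cs\ \ \mbox{in}\ Z^1.
\end{equation}
We claim that
\[
w(x):=u(x)+\zeta(x)-\ep^2\sum_{z\in\Pi_j}\zeta_z(x/\ep)
\]
is a subsolution of the equation in~\eqref{e.pde} in the ball $B:=B_{t_j/2}(a_j)$.

Fix $x\in B$ and let $p:=Dw(x)$. At most $j$ terms of the sum are nonzero at $x$, so $|p-x|\leq Cs+Cj\ep\leq\nu\eta_j$. In particular $p\in B_{t_j}(a_j)$. If $x\notin Z^4$, then $\mathsf c(p)\geq\nu\eta_j$, which exceeds $Cj/\ell$ for large $j$. By Lemma~\ref{l.zeta} and the subadditivity of $\Pu^+$, each of the two terms in the maximum defining $F_0$ is therefore at most $\Pu^+(D^2\zeta)-\beta_j(x/\ep)+Cje$. Consequently
\[
F\!\left(D^2w,Dw,\tfrac x\ep\right)\leq\Pu^+(D^2\zeta)+Cje-\bar F_0(I,p).
\]
If $x\notin Z^1$, the right side is negative by~\eqref{e.macro}, since $Cje<s$ and $\bar F_0(I,p)\geq0$. If $x\in Z^1$, then $p\in Z^2$, and Lemma~\ref{l.gain} gives $\bar F_0(I,p)\geq\ep^{1/2+11\kappa}$. This is much larger than $s$, so the right side is again negative. The claim follows.

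By the maximum principle, $(w-u^\ep)(a_j)\leq\max_{\partial B}(w-u^\ep)$. Hence, for large $j$,
\begin{align*}
2\sup_B|u^\ep-u|&\geq(w-u)(a_j)-\max_{\partial B}(w-u)\\
&\geq\tfrac18st_j^2-Cs\eta_j^2-Cj\ep^2L\geq2\ep^{\frac12+13\kappa}.
\end{align*}
Since $\kappa$ may be taken arbitrarily small, this proves the theorem.
\end{proof}

\begin{remark}\label{r.cell}
The same operator shows that the rate $R^{-1}$ in Theorem~\ref{t.corr} is optimal for the class. Take $M=I$, $p$ as in Lemma~\ref{l.gain} and $R=L_j^{1-\kappa}$. With probability tending to one, $\beta_j$ vanishes in the ball of radius $L_j^{1-\kappa/2}$. The approximate corrector of $F_0$ then solves $R^{-2}\phi_R+\Pu^+(D^2\phi_R)=0$ in that ball. Comparison with $\pm\sum_i\cosh(cy_i/R)$ gives $R^{-2}|\phi_R(0)|\leq C\exp(-cL_j^{\kappa/2})$. By Lemma~\ref{l.gain}, $|R^{-2}\phi_R(0)+\bar F_0(I,p)|\geq R^{-1-4\kappa}$ for large $j$.
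\end{remark}

\end{document}
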